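\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Acal}{\mathscr{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Carleson operators along variable hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carleson operator, singular Radon transform, rotational curvature, van der Corput estimates}
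\subjclass[2020]{42B20, 42B25, 44A12}

\begin{abstract}
We prove Carleson's theorem for the singular Radon transforms of Phong and Stein in the real analytic category. For any analytic family of hypersurfaces in $\R^{n+1}$, $n\ge2$, with nonvanishing rotational curvature, and any finite-dimensional space of analytic phases, the maximally modulated and maximally truncated singular Radon transform is bounded on $L^p$ for all $1<p<\infty$. Neither translation invariance nor algebraic structure is assumed, and resonant phases are allowed. The result applies on the Heisenberg group and on analytic contact manifolds, and it is false for $C^\infty$ families. The proof rests on an inverse theorem at a single scale, which glues phases given on individual hypersurfaces into one function on the ambient space.
\end{abstract}

\maketitle

\section{Introduction}

Carleson's theorem \cite{Car} on the almost everywhere convergence of Fourier series amounts to an $L^2$ estimate for
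\[ f\mapsto\sup_{\lambda\in\R}\Big|\,\mathrm{p.v.}\int f(x-t)e^{i\lambda t}\frac{dt}{t}\Big|. \]
Hunt \cite{Hun} extended it to $L^p$, Sj\"olin \cite{Sjo} to Calder\'on--Zygmund kernels on $\R^n$, and other proofs were given by Fefferman \cite{Fef} and by Lacey and Thiele \cite{LT}. Stein asked whether $\lambda t$ can be replaced by an arbitrary polynomial of bounded degree. This was shown by Stein and Wainger \cite{SW} in the absence of linear terms, by Lie \cite{Lie} in dimension one, and by Zorin-Kranich \cite{ZK} in general. A version on doubling metric measure spaces is proved in \cite{BDJST}. In all of these results the kernel is a function, with some regularity away from the diagonal.

Pierce and Yung \cite{PY} began the study of kernels carried by a hypersurface. Write $x=(x',x_{n+1})\in\R^n\times\R$, and let $K$ be a Calder\'on--Zygmund kernel on $\R^n$.

\begin{thmA}[Pierce--Yung]
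Let $n\ge 2$. For $2\le j\le d$ let $p_j$ be a real homogeneous polynomial of degree $j$ on $\R^n$, where $p_2$ is not a nonzero multiple of $|t|^2$. Then
\[ f\mapsto\sup_{P\in\operatorname{span}(p_2,\dots,p_d)}\Big|\int_{\R^n} f(x'-t,x_{n+1}-|t|^2)e^{iP(t)}K(t)\,dt\Big| \]
is bounded on $L^p(\R^{n+1})$ for $1<p<\infty$.
\end{thmA}

They expected the same to hold with all polynomials of degree at most $d$. Theorem A has since been extended to other quadrics \cite{AMPY} and to larger classes of non-resonant phases \cite{Zha,Zhu}, and analogues for plane curves were obtained in \cite{GPRY,BGH,HL1}. Resonant phases, which give the operator modulation symmetries, were first treated by Becker \cite{Bec}, for certain subspaces of linear modulations and a restricted range of $p$. Hsu and Lie \cite{HL2} have studied the degree one resonant case in all dimensions. These works concern convolution operators along explicit homogeneous surfaces.

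\subsection{The variable coefficient setting}
Singular Radon transforms were introduced by Phong and Stein \cite{PS} in a setting with no translation invariance, and it is there that we work. Let $\gamma(x,t)\in\R^{n+1}$ be real analytic near the origin of $\R^{n+1}\times\R^n$, with $\gamma(x,0)=x$ and $\partial_t\gamma(0,0)$ of rank $n$. Then $t\mapsto\gamma(x,t)$ parametrizes a hypersurface $\Sigma_x$ through $x$. If $F(x,y)$ is a defining function for the relation $y\in\Sigma_x$, the family has \emph{nonvanishing rotational curvature} at the origin when
\begin{equation}\label{rot}
\det\begin{pmatrix}0&\partial_yF\\ \partial_xF&\partial^2_{xy}F\end{pmatrix}(0,0)\ne0 .
\end{equation}
Examples are the translates of a hypersurface with nonzero Gaussian curvature, the horizontal planes of the Heisenberg group, and more generally the surfaces $\exp(\sum t_iX_i)x$, where $X_1,\dots,X_n$ span a contact structure.

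A Calder\'on--Zygmund kernel will mean a $C^1$ function on $\R^n\setminus\{0\}$ with
\begin{equation}\label{CZ}
|K(t)|\le|t|^{-n},\qquad|\nabla K(t)|\le|t|^{-n-1},\qquad\sup_{0<a<b}\Big|\int_{a<|t|<b}K\Big|\le1 .
\end{equation}
Given a vector space $\Acal$ of real phases $\phi(x,t)$, we consider
\begin{equation}\label{Cdef}
\Ccal f(x)=\sup_{\phi\in\Acal}\ \sup_{0<a<b\le r_0}\Big|\int_{a<|t|<b}f(\gamma(x,t))\,e^{i\phi(x,t)}K(t)\,dt\Big|
\end{equation}
for $x$ in $U=\{|x|<r_0\}$.

\subsection{Statement of results}

\begin{thm}\label{main}
Let $n\ge2$, let $\gamma$ be real analytic and satisfy \eqref{rot}, and let $\Acal$ be any finite-dimensional space of real analytic functions defined near the origin of $\R^{n+1}\times\R^n$. If $r_0$ is small enough, then for every $1<p<\infty$ and every $K$ satisfying \eqref{CZ},
\[ \|\Ccal f\|_{L^p(U)}\le C\|f\|_{L^p(\R^{n+1})},\qquad C=C(p,\gamma,\Acal). \]
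\end{thm}

One may take for $\Acal$ all polynomials in $t$ of degree at most $d$, or all functions $P(\gamma(x,t))$ with $P$ a polynomial of degree at most $d$ on $\R^{n+1}$. The second choice gives the maximal modulations, in the usual sense, of the Phong--Stein operator. The hypotheses are invariant under analytic changes of coordinates, so the theorem is really one about analytic manifolds. We know of no earlier Carleson theorem for Radon transforms with variable coefficients. For homogeneous families the local statement becomes global.

\begin{cor}\label{global}
Let $n\ge2$ and $\gamma(x,t)=(x'+t,\ x_{n+1}+B_1x'\cdot t+\frac12B_2t\cdot t)$, where $B_2$ is symmetric and $B_1-B_2$ is invertible. Let $\Acal$ consist of all real polynomials in $t$ of degree at most $d$. Then \eqref{Cdef}, with $r_0=\infty$, is bounded on $L^p(\R^{n+1})$ for $1<p<\infty$.
\end{cor}

For $B_2=0$ and $B_1$ antisymmetric this is a polynomial Carleson theorem for the singular convolution operators of Geller and Stein \cite{GS} on the Heisenberg group. The case $B_1=0$ includes the estimate expected in \cite{PY}.

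The unmodulated theory of \cite{PS} needs only smoothness. Ours does not survive in that generality.

\begin{prop}\label{smooth}
There is a $C^\infty$ function $g$, vanishing to infinite order at $0$, such that for $\gamma(x,t)=x+(t,|t|^2+g(t))$, $\Acal=\R|t|^2$ and a suitable $K$, the operator $\Ccal$ is unbounded on every $L^p$, for every $r_0>0$.
\end{prop}

We do not treat variable curves in the plane, higher codimension, or degenerate curvature. The assumption $n\ge2$ is used only in the inverse theorem (Theorem \ref{inverse}).

\subsection{Outline of the paper}
Section \ref{s:anatomy} describes the method. Sections \ref{s:vdc} to \ref{s:mart} collect preliminary lemmas and state the inverse theorem. Section \ref{s:main} reduces Theorem \ref{main} to an $L^2$ estimate, which is proved in Section \ref{s:L2}. The inverse theorem is proved in Section \ref{s:inverse}, and Corollary \ref{global} and Proposition \ref{smooth} in Section \ref{s:final}.

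Constants $C$ are large, constants $c$ are small and positive, and both may change from line to line. We write $\osc$ for the oscillation of a real function and $\|\cdot\|$ for the operator norm on $L^2$.

\section{Anatomy of the proof}\label{s:anatomy}

After linearization our operator is a sum of pieces $T_j$, living at scale $|t|\approx2^{-j}$, in which the phase $\phi_x(t)$ depends measurably on $x$. The oscillation in $T_j$ is useless when $\phi_x$ agrees, up to a constant, with the restriction to $\Sigma_x$ of one function $\Phi$ on the ambient space. It can then be absorbed into $f$.

In the classical theory $\Phi$ is just the phase itself. Here $\phi_x$ is given on a hypersurface only, so it does not determine $\Phi$. Moreover the relevant $\Phi$ need not come from $\Acal$, and they depend on the scale. For instance, if $\gamma(x,t)=x+(t,|t|^2+t_1^{10})$ and the phases are linear in $t$, then $\Phi(y)=\lambda(y_{n+1}-|y'|^2)$ acts as a symmetry at the scales $|t|\le\lambda^{-1/10}$ but not above them. In general there is no hope of listing these functions.

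The first half of the proof constructs $\Phi$ without identifying it. As in \cite{PY}, the kernel of $T_jT_j^*$ is an oscillatory integral over $\Sigma_u\cap\Sigma_v$, which has dimension $n-1\ge1$. Under the hypotheses of Theorem A this kernel is mostly small. We allow it to be large, and deduce that $\phi_u$ and $\phi_v$ nearly agree on the intersection. We then glue the phases together by interpolation. The model for this step is the plane-versus-plane test of Raz and Safra \cite{RS}. All we retain about the resulting $\Phi$ is that it is holomorphic and lies in a subanalytic family, which suffices for uniform van der Corput estimates.

The second half sums over scales. It follows Fefferman's scheme of densities, trees and forests \cite{Fef}, with distances between frequencies measured by oscillation on balls as in \cite{Lie,ZK,BDJST}. Since our kernels are singular measures, we cannot use the sharp density bounds on which those arguments rely, and trees become orthogonal only when very widely separated. We obtain such separation by sampling the trees at random, a device borrowed from the isolation lemma of Valiant and Vazirani \cite{VV}. This gives an $L^2$ bound that decays like a small power of the density. A vector-valued inequality gives an $L^p$ bound that grows more slowly than any power, and interpolation yields the full range of $p$.

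\section{Preliminary lemmas: van der Corput estimates}\label{s:vdc}

We call a family of functions $\{H_w\}$ \emph{tame} if the set $\{(w,\zeta,H_w(\zeta))\}$ is globally subanalytic, that is, definable in $\R_{\mathrm{an}}$. We use two facts, for which see \cite{DM}. First, holomorphic functions restricted to closed polydiscs in their domains are tame. Tameness is preserved by algebraic operations, composition, differentiation, the passage to uniquely determined solutions of equations, and the conversion of variables into parameters. The parameter set need not be compact. Second, in a globally subanalytic family of sets, the finite members have bounded cardinality.

\begin{lemma}\label{vdc}
Consider a tame family of functions $H$, each holomorphic on a ball $\{|\zeta|<4r\}\subset\C^k$ and real on $\R^k$, where $r$ may be among the parameters. Let $B=\{\zeta\in\R^k:|\zeta|\le r\}$. With constants depending only on the family,
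\begin{enumerate}
\item $r^{|\alpha|}\sup_B|\partial^\alpha H|\le C_\alpha\osc_BH$ for $|\alpha|\ge1$;
\item $|\{\zeta\in B:|H(\zeta)|\le\lambda\}|\le C(\lambda/\sup_B|H|)^c\,|B|$;
\item $|\int e^{iH}a|\le C|B|\,(\|a\|_\infty+r\|\nabla a\|_\infty)\,(\osc_BH)^{-c}$ for $a\in C^1$ supported in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $r=1$. We use the link between valency and Bernstein inequalities, as in \cite{RY}. There is $k_0$ such that the restriction of $H$ to any complex line is constant or takes each value at most $k_0$ times. A $k_0$-valent function $g$ on the unit disc satisfies $|g(z)|\le C(1-|z|)^{-2k_0}\max_{l\le k_0}|g^{(l)}(0)|$, see \cite[Theorem 2.3]{Hay}. Applying this on the discs of radius $3$ about $\zeta_0\in B$ gives
\begin{equation}\label{bern}
X:=\sup_{\zeta\in\C^k,\,|\zeta|\le3/2}|H(\zeta)|\le C\max_{|\alpha|\le k_0}|\partial^\alpha H(\zeta_0)|\qquad\text{for all }\zeta_0\in B.
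\end{equation}
By Cauchy's estimates every derivative of $H$ is $O(X)$ on $B$. Taylor's formula on the real ball of radius $t$ bounds the derivatives at $0$ of order at most $k_0$ by $Ct^{-k_0}\sup_B|H|+CtX$. Taking $t$ small gives $X\le C\sup_B|H|$. This bound, for the tame family $H-H(0)$, proves (1).

By \eqref{bern}, $B$ is covered by boundedly many balls on each of which one derivative of order at most $k_0$ is at least $cX$ in modulus. The classical sublevel set estimate gives (2). For (3), apply \eqref{bern} to $H-H(\zeta_0)$, so that the large derivative has positive order and size at least $c\osc_BH$. Then use a partition of unity and \cite[Chapter VIII, Proposition 5]{Ste}.
\end{proof}

\section{Preliminary lemmas: rescaling and frequencies}\label{s:geom}

After a linear change of coordinates, $\Sigma_x$ is a graph $y_{n+1}=\sigma(x,y')$ with $\sigma(x,x')=x_{n+1}$, and $s=\gamma(x,t)'-x'$ is an analytic change of the variable $t$.

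\subsection{A normal form for the phases}
The next lemma is a variant of \cite[Theorem 8.1]{SS}.

\begin{lemma}\label{normal}
There are $D\ge1$ and analytic functions $\psi_\alpha(x,s)=s^\alpha+O(|s|^{D+1})$, $|\alpha|\le D$, with $\psi_0=1$, such that for $\phi\in\Acal$ and $x$ near $0$ the function $\phi(x,\cdot)$ is a linear combination of the $\psi_\alpha(x,\cdot)$.
\end{lemma}

\begin{proof}
Let $\vec\phi(x,s)=\sum_{\alpha\ne0}a_\alpha(x)s^\alpha$ be the vector formed by a basis of $\Acal$, with the values at $s=0$ subtracted. The ring of germs $\R\{x\}$ is Noetherian, so the module generated by all the vectors $a_\alpha$ is generated by those with $|\alpha|\le D$. Submodules of a finite free module over $\R\{x,s\}$ are closed in the adic topology, by Krull's theorem. Hence $\vec\phi=\sum_{1\le|\alpha|\le D}a_\alpha(x)\tilde\psi_\alpha(x,s)$ with $\tilde\psi_\alpha$ analytic. Replace the Taylor polynomial in $s$ of degree $D$ of $\tilde\psi_\alpha$ by $s^\alpha$. This does not change the sum.
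\end{proof}

From now on $\phi_x(t)=\sum_\alpha c_\alpha(x)\psi_\alpha(x,s)$, with arbitrary measurable real coefficients $c_\alpha$. No estimate will depend on them.

\subsection{Balls, cubes and charts}
Let $\omega\in C_c^\infty(\R^{n+1};\R^n)$ agree with $\nabla_{y'}\sigma(x,x')$ near the origin, and put
\[ \varrho_0(x,y)=|x'-y'|+\big|y_{n+1}-x_{n+1}-\tfrac12(\omega(x)+\omega(y))\cdot(y'-x')\big|^{1/2}. \]
Let $\varrho(x,y)$ be the infimum of $\sum\varrho_0(x_i,x_{i+1})$ over chains from $x$ to $y$. Along a chain of total length $r$ the function $\omega$ varies by $O(r)$, so the metric $\varrho$ is comparable to $\varrho_0$. Its closed balls $B(z,r)$ have measure $\approx r^{n+2}$, and $\varrho(x,\gamma(x,t))\le C_0|t|$ for a constant $C_0\ge1$. We write
\[ B(x,r')\Subset B(z,r)\quad\text{if}\quad\varrho(x,z)+r'\le r . \]

By \cite{Chr} there are nested partitions $\Dcal_j$, $j\in\Z$, of $\R^{n+1}$ into cubes with the following properties. A cube $Q\in\Dcal_j$ has diameter at most $2^{-j}$ and contains a ball $B(z_Q,c2^{-j})$, and the points within distance $t2^{-j}$ of its boundary have measure at most $Ct^c|Q|$. Cubes are always regarded together with their level $j$. We write $Q_j(x)$ for the cube of $\Dcal_j$ containing $x$.

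For $z$ near $0$ and small $\rho>0$ define the chart
\[ \Theta_{z,\rho}(u)=\big(z'+\rho u',\ \sigma(z,z'+\rho u')+\rho^2u_{n+1}\big). \]
It has constant Jacobian, and it identifies $B(z,\rho)$ with a set between two fixed Euclidean balls. In this chart the hypersurface attached to $u$ is the graph of
\[ \sigma_{z,\rho}(u,y')=\rho^{-2}\big[\sigma(\Theta_{z,\rho}(u),z'+\rho y')-\sigma(z,z'+\rho y')\big]. \]
We have $\sigma_{z,\rho}(u,u')=u_{n+1}$. Taylor expansion of $\nabla_{y'}\sigma_{z,\rho}$ then gives
\begin{equation}\label{flat}
\sigma_{z,\rho}(u,y')=u_{n+1}+M_zu'\cdot(y'-u')+O(\rho R^3)
\end{equation}
for complex $|u|,|y'|\le R$, where $1\le R\le c/\rho$. Here $M_z$ is the restriction of $\partial_x\nabla_{y'}\sigma(z,z')$ to the tangent space of $\Sigma_z$, which is the kernel of $\partial_x\sigma(z,z')$. Thus \eqref{rot} says exactly that $M_z$ is invertible for $z$ near $0$. On bounded sets in the chart,
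\begin{equation}\label{compare}
c|u-v|\le\rho^{-1}\varrho(\Theta_{z,\rho}u,\Theta_{z,\rho}v)\le C|u-v|^{1/2}.
\end{equation}
If $B(x,r')\Subset B(z,r)$, $x=\Theta_{z,r}(w)$ and $\mu=r'/r$, then
\begin{equation}\label{trans}
\Theta_{z,r}^{-1}\Theta_{x,r'}(u)=\big(w'+\mu u',\ \sigma_{z,r}(w,w'+\mu u')+\mu^2u_{n+1}\big).
\end{equation}
These maps form a tame family and are uniformly bounded on bounded complex sets.

\subsection{Frequencies and the inverse theorem}
For $j\ge j_0$, with $j_0$ large, let $K_j$ be supported in $|t|\le2^{-j-1}$ and satisfy
\begin{equation}\label{Kj}
\int K_j=0,\qquad|K_j|\le C2^{jn},\qquad|\nabla K_j|\le C2^{j(n+1)}.
\end{equation}
Put
\[ T_jf(x)=\one_U(x)\int f(\gamma(x,t))e^{-i\phi_x(t)}K_j(t)\,dt . \]

Let $\Gamma$ be a large constant depending only on $\gamma$, and let $\Hcal$ be a tame family of functions holomorphic on $\{|u|<\Gamma\}\subset\C^{n+1}$ and real on $\R^{n+1}$. A \emph{frequency} with \emph{domain} $B(z,r)$ is a function $\Phi=H\circ\Theta_{z,r}^{-1}$ with $H\in\Hcal$ and $r$ small. When $B(x,C_02^{-j})\Subset B(z,r)$, we measure how well $\Phi$ matches the phase at $x$ by
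\[ d_j(x,\Phi)=\osc_{|t|\le2^{-j}}\big(\phi_x(t)-\Phi(\gamma(x,t))\big). \]
This quantity is nonincreasing in $j$.

\begin{thm}[Inverse theorem]\label{inverse}
There are a tame family $\Hcal$ and constants $C_*,\delta_0>0$, depending only on $\gamma$ and $\Acal$, with the following property. Let $0<\delta<\delta_0$, let $Q\in\Dcal_j$ with $2^{-j}\le\delta^{C_*}$, and let $E\subset Q\cap U$. If $\|\one_ET_j\|\ge\delta$, then there is a frequency $\Phi$, whose domain is centered at $z_Q$ and has radius at least $2^{-j}/\delta$, such that
\[ |\{x\in E:d_j(x,\Phi)\le\delta^{-C_*}\}|>\delta^{C_*}|Q| . \]
\end{thm}

We fix this $\Hcal$ until Section \ref{s:inverse}.

\begin{lemma}\label{freq}
Let $\Phi,\Phi'$ be frequencies and $\Psi=\Phi-\Phi'$. Assume that the ball named in each statement is $\Subset$ the domains of the frequencies involved.
\begin{enumerate}
\item \textup{(Ball $B(x,C_02^{-j})$.)} Let $\psi=\phi_x-\Phi(\gamma(x,\cdot))$. Every derivative of positive order of $\psi(2^{-j}\cdot)$ is $O(d_j(x,\Phi))$ on the unit ball. Moreover
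\[ d_k(x,\Phi)\le C2^{j-k}d_j(x,\Phi)\quad(k\ge j),\qquad\Big|\int e^{-i\psi}K_j\Big|\le Cd_j(x,\Phi)^{-c}. \]
\item \textup{(Ball $B_Q:=B(z_Q,(C_0+1)2^{-j})$, $Q\in\Dcal_j$.)} For $\lambda>0$,
\[ \Big|\Big\{x\in Q:\osc_{|t|\le2^{-j}}\Psi(\gamma(x,t))\le\lambda\Big\}\Big|\le C\big(\lambda/\osc_{B_Q}\Psi\big)^c|Q| . \]
\item \textup{(Ball $B=B(z,r)$.)} If $J\in\Dcal_k$ and $J\subset B$, then
\[ \Big|\int_Je^{i\Psi}\Big|\le C(2^kr)^C\big(\osc_B\Psi\big)^{-c}|J| . \]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trans}, in the chart of the named ball all these functions belong to tame families and are holomorphic on a complex ball which is as large as we need, if $\Gamma$ is large. Thus (1) follows from Lemma \ref{vdc}.

For (2), work in the chart $\Theta_{z_Q,2^{-j}}$ and consider
\[ H(u,y')=\Psi\big(y',\sigma_{z_Q,2^{-j}}(u,y')\big)-\Psi(u) \]
on a fixed large ball. By \eqref{flat}, through each point $y$ of a bounded region pass two surfaces, with $u'=y'$ and $u'=y'+e_1$, whose tangent spaces span $\R^{n+1}$ uniformly. Hence $\osc_{B_Q}\Psi\le C\sup|\nabla_{y'}H|\le C\sup|H|$. If $u$ is in the set to be estimated, then $|H(u,y')|\le\lambda$ for $|y'-u'|\le c$. Now apply Lemma \ref{vdc}(2).

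For (3), mollify $\one_J$ at the Euclidean scale $t^2$ in the chart of $B$. By \eqref{compare} the error in $L^1$ is at most $C(2^krt)^c|J|$. By Lemma \ref{vdc}(3) the mollified integral is at most $C|B|t^{-2}(\osc_B\Psi)^{-c}$. Choose $t$ to be a small negative power of $\osc_B\Psi$.
\end{proof}

\section{Preliminary lemmas: martingale decomposition}\label{s:mart}

Let $\E_k$ be the conditional expectation for $\Dcal_k$ and $\Delta_k=\E_k-\E_{k-1}$. Fix a smooth cutoff $\chi$, equal to $1$ on $U$ and supported near the origin. For $a\in C^1$ supported in the unit ball put
\[ T_j^{[a]}F(x)=\chi(x)\int F(\gamma(x,2^{-j}s))a(s)\,ds , \]
and write $T_j^0$ when $a(s)=2^{-jn}K_j(2^{-j}s)$. Finally let
\[ S_{\mu,\nu}=\sum_{j\ge j_0}\Delta_{j+\mu}T_j^0\Delta_{j+\nu},\qquad T^0_*F=\sup_{k}\Big|\sum_{j_0\le j\le k}T^0_jF\Big| . \]

\begin{lemma}\label{mart}
\begin{enumerate}
\item For $k>j$, $\ \|T_j^{[a]}\Delta_k\|+\|\Delta_kT_j^{[a]}\|\le C2^{-c(k-j)}\|a\|_{C^1}$.
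\item For $k\le j$,
\[ \Big\|\chi(x)\int_{|s|\le1}|\Delta_kF(\gamma(x,2^{-j}s))-\Delta_kF(x)|\,ds\Big\|_2\le C2^{-c(j-k)}\|\Delta_kF\|_2 . \]
\item $\|S_{\mu,\nu}\|\le C2^{-c(|\mu|+|\nu|)}$ for $\mu,\nu\in\Z$.
\item For $1<p\le q<\infty$, $\ \|(\sum_i|T^0_*F_i|^q)^{1/q}\|_p\le C_{p,q}\|(\sum_i|F_i|^q)^{1/q}\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator is local at scale $2^{-j}$, so we may work in one chart at that scale. Let $\|a\|_{C^1}=\|F\|_2=1$. Mollifying $a$ at scale $\ep$ changes the operator by $O(\ep)$. By \eqref{flat} the mollified operator and its adjoint are Radon transforms with uniformly nonvanishing rotational curvature. They therefore map $L^2$ to the Sobolev space $H^{n/2}$, with norm $O(\ep^{-C})$, see \cite[Chapter XI, \S3]{Ste}. Mollifying the output as well, we find that it is within $O(\ep)$ in $L^2$ of a function with Lipschitz constant $O(\ep^{-C})$. By \eqref{compare}, $\Delta_k$ of it has norm $O(\ep+\ep^{-C}2^{j-k})$. Optimize in $\ep$.

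(2) The integrand vanishes unless $x$ is within $C_02^{-j}$ of the boundary of $Q_k(x)$, and it is controlled by the values of $\Delta_kF$ on boundedly many neighboring cubes. Use the small boundary property.

(3) It suffices to show that $T_j^0\Delta_k$ and $(T_j^0)^*\Delta_k$ have norm $O(2^{-c|j-k|})$. For $k>j$ this is (1). For $k\le j$ use (2), its analogue for the inverses of the maps $\gamma(\cdot,t)$, and the following two facts. First, $T_j^01=0$. Second, $(T^0_j)^*1=O(2^{-j})$ with fixed compact support, by \eqref{Kj} and a change of variables. Multiplying $\Delta_kF$ by this function costs a factor $O(2^{k-j})$, also when $k<0$.

(4) Let $b$ be supported in $Q\in\Dcal_k$ with mean zero, possibly with values in $\ell^q$. The $j$-th term of $S_{\mu,\nu}b$ vanishes for $j\le k-\nu$, is supported in $B(z_Q,C2^{-k})$ for $j\ge k+|\mu|$, and always has $L^1$ norm $O(\|b\|_1)$. So the integral of $|S_{\mu,\nu}b|$ off that ball is at most $C(|\mu|+|\nu|)\|b\|_1$, and likewise for the adjoint. The Calder\'on--Zygmund decomposition and interpolation with (3) show that $S_{\mu,\nu}$ has exponentially decaying norm on $L^q$, hence on $L^q(\ell^q)$. The same argument with values in $\ell^q$ extends this to $L^p(\ell^q)$ for $1<p\le q$. Finally $T^0_*F\le\sum_{\mu,\nu}\sup_k|\E_kS_{\mu,\nu}F|$, and Doob's inequality holds on $L^p(\ell^q)$.
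\end{proof}

\section{The proof of Theorem \ref{main}}\label{s:main}

\subsection{Linearization}
The maximal function
\[ \Mcal f(x)=\one_U(x)\sup_{0<r\le r_0}r^{-n}\int_{|t|\le r}|f(\gamma(x,t))|\,dt \]
is bounded on $L^p$ for $1<p\le\infty$, see \cite{PS,CNSW}. Cut $K$ smoothly into dyadic pieces, and correct their means by a telescoping sum of bump functions, which is possible by \eqref{CZ}. This gives kernels $K_j$ as in \eqref{Kj} such that each integral in \eqref{Cdef} differs by $O(\Mcal f)$ from a difference of two partial sums over $j\ge j_0$. By monotone convergence and the Marcinkiewicz theorem, it suffices to prove weak type $(p,p)$ bounds, for all $1<p<\infty$, for
\[ Tf(x)=\sum_{j=j_0}^{\bar j(x)}T_jf(x), \]
uniformly in the phases $\phi_x$ and the bounded measurable function $\bar j$. All scales below lie in $[j_0,\sup\bar j]$.

We show that every measurable $G\subset U$ has a subset $G'$ with
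\begin{equation}\label{goal}
|G'|\ge|G|/2,\qquad\|\one_{G'}Tf\|_p\le C_p\|f\|_p .
\end{equation}
The weak type bound follows on taking $G=\{|Tf|>\alpha\}$.

Let $S$ be a large integer, fixed at the end of Section \ref{s:L2}. Multiplicative constants may depend on $S$, but exponents will not. For $0\le s\le S$ put
\[ \lambda_s=(3C_0+4)(S+1-s),\qquad A=\lambda_0+1 . \]
Let $m_0$ be large depending on $S$, and take $j_0=m_0$. For each $m\ge m_0$ we use the parameters
\[ \eta=2^{-m},\qquad N=\eta^{-3},\qquad R_0=\eta^{-C_1},\qquad R_{s+1}=R_s^{C_2}, \]
where $C_1\ge3$ and $C_2$ are large constants.

\subsection{Selection of tops}
Fix $m\ge m_0$. An \emph{$m$-tile} is a pair $(Q,\Phi)$, where $Q\in\Dcal_j$ and $B(z_Q,mA2^{-j})$ is $\Subset$ the domain of the frequency $\Phi$. It is \emph{dense} if
\[ E(Q,\Phi)=\{x\in G\cap Q:d_j(x,\Phi)\le1/\eta\} \]
has measure greater than $\eta|Q|$.

We select dense tiles $\tau=(Q_\tau,\Phi_\tau)$, called \emph{tops}, going through the cubes from large to small. A top lies \emph{over} $Q$ if $Q_\tau$ is $Q$ or an ancestor of $Q$. As long as fewer than $N$ tops lie over $Q$, we select, if there is one, a dense tile $(Q,\Phi)$ such that
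\begin{equation}\label{sepsel}
\osc_{B_Q}(\Phi-\Phi_\tau)>R_0/2\quad\text{for every top $\tau$ over $Q$ selected so far.}
\end{equation}

By Lemma \ref{freq}(2), the new set $E(Q,\Phi)$ meets each earlier $E(Q_\tau,\Phi_\tau)$ in measure at most $C(\eta R_0)^{-c}|Q|$. This is less than $\eta|Q|/2N$ if $C_1$ is large. So at least half of $E(Q,\Phi)$ is new, and $\sum_\tau|Q_\tau|\le2|G|/\eta$.

For $Q_\tau\in\Dcal_j$ write $\rho_\tau=2^{-j}$, $z_\tau=z_{Q_\tau}$ and $B_\tau=B(z_\tau,A\rho_\tau)$. The set
\[ Z_m=\Big\{\sum_\tau\one_{B(z_\tau,3A\rho_\tau)}\ge N\Big\} \]
has measure at most $C\eta^2|G|$. We now discard the tops with $Q_\tau\subset Z_m$. The remaining ones satisfy
\begin{equation}\label{overlap}
\sum_\tau\one_{B_\tau}\le N\quad\text{everywhere.}
\end{equation}
Indeed, among the balls $B_\tau$ containing a given point take a smallest one, and pick $x\in Q_\tau\setminus Z_m$. Then $x\in B(z_{\tau'},3A\rho_{\tau'})$ for all the others.

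For $x\in G$ and $0\le s\le S$, let $\Bcal_s(x,j)$ be the set of remaining tops $\tau$ such that
\begin{equation}\label{Bdef}
2^{-j}\le\rho_\tau,\qquad B(x,\lambda_s2^{-j})\Subset B_\tau,\qquad d_j(x,\Phi_\tau)\le R_s .
\end{equation}
These sets increase with $s$ and with $j$, and have at most $N$ elements. Let $j_m(x)$ be the least $j$ with $\Bcal_0(x,j)\ne\emptyset$, or $\infty$ if there is none.

\begin{lemma}\label{light}
Let $x\in G\setminus Z_m$ and $j_0\le k\le j<j_m(x)$. Then no $m$-tile $(Q_k(x),\Phi)$ with $d_j(x,\Phi)\le1/\eta$ is dense. Moreover, for $j\ge m$,
\begin{equation}\label{single}
\|\one_{\{x\in G\setminus Z_m:\ j<j_m(x)\}}T_j\|\le C2^{-m/C_*}.
\end{equation}
\end{lemma}

\begin{proof}
Fewer than $N$ tops lie over $Q_k(x)$, since $x\notin Z_m$. So if the tile were dense, \eqref{sepsel} would fail for some top $\tau$ over $Q_k(x)$, and this top has not been discarded. Then $d_j(x,\Phi_\tau)\le1/\eta+R_0/2\le R_0$, whence $\tau\in\Bcal_0(x,j)$, a contradiction.

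Now apply Theorem \ref{inverse} with $\delta=2^{-m/C_*}$, noting that $1/\delta\ge mA$ for $m\ge m_0$. If the operator in \eqref{single}, restricted to a cube $Q\in\Dcal_j$, had norm at least $\delta$, we would obtain a dense $m$-tile of the kind just excluded. Since $T_j$ is local at scale $2^{-j}$, this proves \eqref{single}.
\end{proof}

\subsection{Random sampling}
A \emph{sample} is a pair $(\Scal,s)$, where $\Scal$ is a set of tops and $0\le s<S$. It \emph{isolates} $(x,j)$ if $\Scal\cap\Bcal_{s+1}(x,j)$ has exactly one element, and that element lies in $\Bcal_s(x,j)$. For fixed $x$, the $j$ isolated by a given sample form an interval, and the top is the same for all of them. This follows from the monotonicity in $j$.

\begin{lemma}\label{sample}
There are $N'\le Cm^2N^{1/S}$ samples and a set $Z_m'$ of measure at most $C\eta|G|$, such that each $(x,j)$ with $x\in G\setminus Z_m'$ and $j\ge j_m(x)$ is isolated by one of the samples.
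\end{lemma}

\begin{proof}
Choose $s\in[0,S)$ and $k\in[1,3m+1]$ uniformly, and put each top into $\Scal$ independently with probability $2^{-k}$. Fix $(x,j)$ with $j\ge j_m(x)$. Since $1\le\#\Bcal_0\le\#\Bcal_S\le N$, there are $s,k$ with
\[ \#\Bcal_{s+1}\le N^{1/S}\#\Bcal_s,\qquad2^{k-2}<\#\Bcal_{s+1}\le2^{k-1}. \]
Given this choice, $(x,j)$ is isolated with probability
\[ \#\Bcal_s\,2^{-k}(1-2^{-k})^{\#\Bcal_{s+1}-1}\ge N^{-1/S}/8 . \]
So $Cm^2N^{1/S}$ independent samples all fail with probability at most $\eta^4$. For fixed $x$, the tuple $(\Bcal_s(x,j))_s$ takes at most $(S+1)N$ values as $j\ge j_m(x)$ varies. Hence the expected measure of the set of $x$ with some failure is at most $(S+1)\eta|G|$.
\end{proof}

\subsection{Decomposition of the operator}
Put $G'=G\setminus\bigcup_{m\ge m_0}(Z_m\cup Z_m')$. Then $|G'|\ge|G|/2$ if $m_0$ is large. For $x\in G'$ define the interval of scales
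\[ I_m(x)=\big\{j\le\bar j(x):\ j\ge m,\ j\ge j_m(x),\ \text{and }j<j_{m'}(x)\text{ for }m_0\le m'<m\big\}, \]
and set $T^{(m)}f(x)=\one_{G'}(x)\sum_{j\in I_m(x)}T_jf(x)$.

The intervals $I_m(x)$ are disjoint. A scale $j\le\bar j(x)$ lying in none of them satisfies $j<j_m(x)$ for $m=j$. By \eqref{single}, the contribution of such points to $T_j$ has norm $O(2^{-cj})$ on $L^2$. It has norm $O(1)$ on $L^1$ and $L^\infty$, so these contributions are summable on $L^p$. It remains to sum the $T^{(m)}$.

\begin{prop}\label{Lp}
For $1<p\le q<\infty$, $\ \|T^{(m)}f\|_p\le C_{p,q}\,m\,2^{3m/q}\|f\|_p$.
\end{prop}

\begin{prop}\label{L2}
If $S$ is large enough, then $\|T^{(m)}\|\le C2^{-cm}$ for $m>m_0$.
\end{prop}

Since $q$ is arbitrary, interpolation gives $\|T^{(m)}\|_{L^p\to L^p}\le C_p2^{-c_pm}$ for every $1<p<\infty$. This proves \eqref{goal}, and with it Theorem \ref{main}.

\begin{proof}[Proof of Proposition \ref{Lp}]
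Put $F_\tau=e^{-i\Phi_\tau}f\one_{B_\tau}$. If $\tau\in\Bcal_s(x,j)$ for some $s$, then
\begin{equation}\label{gauge}
T_jf(x)=e^{i\Phi_\tau(x)-i\phi_x(0)}\,T_j^0F_\tau(x)+O\big(\min(1,d_j(x,\Phi_\tau))\,\Mcal f(x)\big).
\end{equation}
Choose $\tau\in\Bcal_0(x,\min I_m(x))$. By Lemma \ref{freq}(1), the errors sum over $j\in I_m(x)$ to $O(\log R_0)\Mcal f(x)$. Hence
\[ |T^{(m)}f|\le Cm\,\Mcal f+2\Big(\sum_\tau|T_*^0F_\tau|^q\Big)^{1/q}. \]
Apply Lemma \ref{mart}(4), noting that $(\sum_\tau|F_\tau|^q)^{1/q}\le N^{1/q}|f|$ by \eqref{overlap}.
\end{proof}

\section{The proof of Proposition \ref{L2}}\label{s:L2}

\subsection{Division into trees}
By Lemma \ref{sample}, $I_m(x)$ is covered by $N'$ intervals, one for each sample. Shortening them, we partition $I_m(x)$ into intervals indexed by the samples, each isolated by its own sample. Accordingly $T^{(m)}$ is a sum of $N'$ operators, and we estimate one of them.

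Fix its sample $(\Scal,s)$ and write $R=R_s$, so that $N\le R$ and $\log R\le Cm$. Each $x$ now has an interval $I(x)\subset I_m(x)$ and, if that is nonempty, a top $\tau(x)\in\Scal$. The sets $X_\tau=\{x:\tau(x)=\tau\}$ are disjoint. We call $(x,j)$ a \emph{member} of $\tau$ if $x\in X_\tau$ and $j\in I(x)$.

For $x\in X_\tau$ abbreviate $d_j=d_j(x,\Phi_\tau)$, let $\psi_x=\phi_x-\Phi_\tau(\gamma(x,\cdot))$, and define
\[ \tilde T_jF(x)=\int F(\gamma(x,t))e^{-i(\psi_x(t)-\psi_x(0))}K_j(t)\,dt . \]
Split $I(x)$ into the interval $I'(x)$ where $d_j\le1/R$ and the remainder $I''(x)$. Since $d_j\le R$ on $I(x)$, Lemma \ref{freq}(1) gives
\[ \#I''(x)\le Cm,\qquad\sum_{j\in I'(x)}d_j\le C/R . \]
For $\ell\ge1$ define
\[ V_\tau^\ell F=\one_{X_\tau}\Big(\sum_{j\in I'(x)}T^0_j\E_{j+\ell}F+\sum_{j\in I''(x)}\tilde T_j\E_{j+\ell}F\Big), \]
and let $V_\tau$ be the same operator without the factors $\E_{j+\ell}$. By \eqref{gauge}, the operator to be estimated is
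\begin{equation}\label{forest}
f\mapsto\sum_{\tau\in\Scal}e^{-i\psi_x(0)}V_\tau F_\tau+O(R^{-1}\Mcal f).
\end{equation}

\subsection{A single tree}

\begin{lemma}\label{tree}
There is $c_0\in(0,1]$, independent of $S$, such that
\[ \|V_\tau\|\le Cm^2\eta^{c_0},\qquad\|V_\tau-V_\tau^\ell\|\le CR^C2^{-c\ell}. \]
\end{lemma}

\begin{proof}
\emph{The density.} Call a member $(x,j)$ \emph{close} if $d_j(x,\Phi_\tau)\le2^{m-1}$, and let $X^*$ be the set of points having a close member. Call a cube \emph{occupied} if it is $Q_k(x)$ for some close member $(x,j)$ with $j\ge k$. Ancestors of occupied cubes are occupied. For $y\in X^*$ let $\kappa(y)$ be the largest $k$ for which $Q_k(y)$ is occupied. Then $\kappa(y)\ge j$ for every close member $(y,j)$. The cubes $J=Q_{\kappa(y)+1}(y)$ are disjoint or equal, and $\kappa$ is constant on $X^*\cap J$.

Let $\hat J$ be the parent of such a $J$. The domain of $\Phi_\tau$ contains $B(z_\tau,mA\rho_\tau)$ in the sense of $\Subset$. So \eqref{Bdef}, applied to a close member $(y,j)$ with $y\in J$, shows that $(\hat J,\Phi_\tau)$ is an $(m-1)$-tile. Every member $(x,j)$ has $j<j_{m-1}(x)$, and $\hat J$ is occupied, so this tile is not dense by Lemma \ref{light}. Its set $E(\hat J,\Phi_\tau)$ contains $X^*\cap J$. Thus $|X^*\cap J|\le C\eta|J|$.

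For $\mu\ge0$ and $W\in L^2$, the function $\sup_{k\le\kappa+\mu}|\E_kW|$ is constant on the subcubes of $J$ of level $\kappa+1+\mu$. In these, $X^*$ has density at most $C2^{(n+2)\mu}\eta$. Doob's inequality gives
\begin{equation}\label{dens}
\int_{X^*}\sup_{k\le\kappa+\mu}|\E_kW|^2\le C\min(1,2^{(n+2)\mu}\eta)\,\|W\|_2^2 .
\end{equation}

\emph{The scales in $I'(x)$.} These members are close. Expand $T_j^0=\sum_{\mu,\nu}\Delta_{j+\mu}T^0_j\Delta_{j+\nu}$. Because $I'(x)$ is an interval, the sum over $j\in I'(x)$ of the $(\mu,\nu)$ term is a difference of two values $\E_kS_{\mu,\nu}F(x)$ with $k\le\kappa(x)+\mu$. By \eqref{dens} and Lemma \ref{mart}(3) it has norm at most
\[ C\min(1,2^{(n+2)|\mu|}\eta)^{1/2}\,2^{-c(|\mu|+|\nu|)}. \]
The sum over all $\mu,\nu$ is $O(\eta^c)$. The terms with $\nu>\ell$, which make up the contribution to $V_\tau-V_\tau^\ell$, sum to $O(2^{-c\ell})$.

\emph{The scales in $I''(x)$.} Let $E_j=\{x\in X_\tau:j\in I''(x)\}$. Write
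\[ \one_{E_j}\tilde T_jF=\one_{E_j}(\tilde T_j1)\,\E_jF+\sum_{k\in\Z}D_{j,k}F, \]
where $D_{j,k}=\one_{E_j}\tilde T_j\Delta_k$ for $k>j$, and $D_{j,k}=\one_{E_j}(\tilde T_j-(\tilde T_j1))\Delta_k$ for $k\le j$. We claim that
\begin{equation}\label{Djk}
\|D_{j,k}\|\le C\min\big(\eta^c,\ R^C2^{-c|j-k|}\big).
\end{equation}

Up to unimodular factors $\tilde T_j$ is $T_j$. So \eqref{single}, at level $m-1$, gives $\|\one_{E_j}\tilde T_j\|\le C\eta^c$. By locality, $\|\one_{E_j\cap Q}\tilde T_j1\|_2\le C\eta^c|Q|^{1/2}$ for $Q\in\Dcal_j$. Since $\Delta_kF$ is constant on such $Q$ when $k\le j$, the first bound in \eqref{Djk} follows.

The second bound is Lemma \ref{mart}(2) when $k\le j$. For $k>j$, Lemma \ref{freq}(1) allows us to write, for $|s|\le1/2$,
\[ e^{-i(\psi_x(2^{-j}s)-\psi_x(0))}=\int c_x(\xi)e^{i\xi\cdot s}\,d\xi,\qquad|c_x(\xi)|\le CR^C(1+|\xi|)^{-n-2}. \]
Apply Lemma \ref{mart}(1) for each $\xi$. This proves \eqref{Djk}.

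Each point lies in at most $Cm$ of the sets $E_j$, and $D_{j,k}=D_{j,k}\Delta_k$. Therefore
\[ \Big\|\sum_jD_{j,j+\nu}\Big\|\le Cm^{1/2}\min\big(\eta^c,\ R^C2^{-c|\nu|}\big). \]
The sum over all $\nu$ is $O(m^{3/2}\eta^c)$, and the sum over $\nu>\ell$ is $O(R^C2^{-c\ell})$.

There remain the terms $(\tilde T_j1)\E_jF$, of which there are at most $Cm$ at each point. If $(x,j)$ is not close, then $|\tilde T_j1(x)|\le C\eta^c$ by Lemma \ref{freq}(1), and we use Doob's inequality. If it is close, we use \eqref{dens} with $\mu=0$. The total is $O(m\eta^c)$.
\end{proof}

\subsection{Orthogonality of trees}
Choose $\ell$ with $2^\ell\approx R^{C_3}$, where $C_3$ is so large that $N^{1/2}\|V_\tau-V^\ell_\tau\|\le C\eta$. The sets $X_\tau$ are disjoint, so by \eqref{overlap} we may replace $V_\tau$ by $V^\ell_\tau$ in \eqref{forest}, with an error of norm $O(\eta)$. The adjoint of the resulting main term sends $g$ to $\sum_\tau h_\tau$, where
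\[ h_\tau=e^{i\Phi_\tau}(V^\ell_\tau)^*\big(\one_{X_\tau}e^{i\psi_x(0)}g\big). \]
Call a cube \emph{$\tau$-marked} if, for some member $(x,j)$ of $\tau$, it lies in $\Dcal_{j+\ell}$ and meets $B(x,C_02^{-j})$. These cubes lie in $B_\tau$, and $e^{-i\Phi_\tau}h_\tau$ is a finite linear combination of their indicator functions.

\begin{lemma}\label{orth}
If $C_2$ is large, then $|\langle h_\tau,h_{\tau'}\rangle|\le CN^{-1}\int|h_\tau||h_{\tau'}|$ for distinct $\tau,\tau'\in\Scal$.
\end{lemma}

\begin{proof}
Consider the maximal cubes $J$ which lie in a $\tau$-marked cube and in a $\tau'$-marked cube, and contain no marked cube of either kind of a finer level than their own. They partition a set containing the support of $h_\tau\overline{h_{\tau'}}$. On each of them this product is a constant times $e^{i\Psi}$, where $\Psi=\Phi_\tau-\Phi_{\tau'}$.

Let $J\in\Dcal_k$ be one of these cubes, and put $r=2^{\ell-k}$. By maximality, the parent of $J$ contains a marked cube of level at least $k$. By symmetry we may assume that it comes from a member $(x,j)$ of $\tau$. Then
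\[ 2^{-j}\le r,\qquad\varrho(x,z_J)\le(C_0+2)r . \]
Since $J$ lies in a $\tau'$-marked cube, $\tau'$ has a member $(x',j')$ with
\[ r\le2^{-j'},\qquad\varrho(x',z_J)\le(C_0+1)2^{-j'} . \]
By \eqref{Bdef} for this member, the ball $B=B(z_J,(2C_0+3)r)$ is $\Subset B_{\tau'}$. Likewise $B\Subset B_\tau$, since $J$ lies in a $\tau$-marked cube.

As $\lambda_s-\lambda_{s+1}=3C_0+4$, we also have $2^{-j}\le\rho_{\tau'}$ and $B(x,\lambda_{s+1}2^{-j})\Subset B_{\tau'}$. But $\tau'\notin\Bcal_{s+1}(x,j)$, because $(x,j)$ is isolated with top $\tau$. Hence $d_j(x,\Phi_{\tau'})>R_{s+1}$, while $d_j(x,\Phi_\tau)\le R$. The ball $B$ contains $\gamma(x,t)$ for $|t|\le2^{-j}$, so $\osc_B\Psi\ge R^{C_2}-R$. By Lemma \ref{freq}(3),
\[ \Big|\int_Je^{i\Psi}\Big|\le C2^{C\ell}R^{-cC_2}|J|\le CN^{-1}|J| \]
for large $C_2$. Sum over $J$.
\end{proof}

By Lemma \ref{orth}, \eqref{overlap} and Lemma \ref{tree},
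\[ \Big\|\sum_\tau h_\tau\Big\|_2^2\le C\sum_\tau\|h_\tau\|_2^2\le C(m^2\eta^{c_0})^2\|g\|_2^2 . \]
So \eqref{forest} has norm $O(m^2\eta^{c_0})$. Summing over the $N'$ samples gives
\[ \|T^{(m)}\|\le Cm^4\,2^{3m/S-c_0m}. \]
Taking $S\ge6/c_0$ proves Proposition \ref{L2}. \qed

\section{The proof of Theorem \ref{inverse}}\label{s:inverse}

Let $z=z_Q$ and $\rho=2^{-j}$. We work in the chart $\Theta_{z,\rho}$, and write $\sigma$, $M$ and $\Sigma_u$ for $\sigma_{z,\rho}$, $M_z$ and the graph of $\sigma(u,\cdot)$. Then $E$ is a bounded set, and $\one_ET_j$ becomes
\[ Tf(u)=\one_E(u)\int f(y',\sigma(u,y'))e^{-i\phi_u(y')}a(u,y')\,dy' , \]
where $a$ has bounded support and is bounded in $C^1$ as a function of $y'$. Put
\[ \ep=\delta^{31(D+2)} . \]
We assume that $\rho\le\ep^{A_1}$, with $A_1$ large depending on $n$ and $D$. This holds if $C_*$ is large. By \eqref{flat}, on complex balls of radius $\ep^{-6}$ the surfaces $\Sigma_u$ then differ from hyperplanes with slope $Mu'$ by a high power of $\ep$.

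Let $\mathscr P$ be the space of polynomials of degree at most $D$ on $\C^n$. For $p=\sum c_\alpha s^\alpha\in\mathscr P$ set
\[ p[u](y')=\sum_\alpha c_\alpha\,\rho^{-|\alpha|}\psi_\alpha\big(\Theta_{z,\rho}(u),\rho(y'-u')\big). \]
Then $\phi_u=p_u[u]$ for some real $p_u\in\mathscr P$. On the same balls, Lemma \ref{normal} gives
\begin{equation}\label{nearpoly}
p[u](y')=p(y'-u')+O(\rho\ep^{-C}\|p\|).
\end{equation}

Suppose that $u',v'$ are real and bounded, $|u'-v'|\ge\ep$, and $|u_{n+1}|,|v_{n+1}|\le\ep^{-3}$, where $u_{n+1}$ may be complex. Let $\theta$ be the unit vector along $M(u'-v')$, and let $O:\R^{n-1}\to\theta^\perp$ be an isometry. By Rouch\'e's theorem, for complex $|\zeta|\le4\ep^{-3}$ the equation $\sigma(u,y')=\sigma(v,y')$ has a unique solution
\[ y'=\pi_{u,v}(\zeta)=O\zeta+s\theta,\qquad|s|\le\ep^{-5}. \]
It is holomorphic in $(\zeta,u_{n+1})$, and lies within $O(\rho\ep^{-C})$ of the corresponding solution for the hyperplanes. All the functions just introduced form tame families.

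\subsection{Many triangles}
The kernel of $TT^*$ is
\[ k(u,v)=\one_E(u)\one_E(v)\int e^{-i(\phi_u-\phi_v)(y')}a(u,y')\overline{a(v,y')}\,\boldsymbol\delta\big(\sigma(u,y')-\sigma(v,y')\big)\,dy' , \]
where $\boldsymbol\delta$ is the Dirac mass. Write $k=k_0+k_1$, with $k_0$ the part where $|u'-v'|\le\delta^7$. Integrating first in $v_{n+1}$, we see from Schur's test that $k_0$ has operator norm $O(\delta^{7n})$, and also that $\iint|k_1|\le C$. Moreover $|k_1|\le C\delta^{-7}$.

The eigenvalues $\mu_i$ of the Hermitian kernel $k_1$ therefore satisfy
\[ \sum\mu_i^2\le C\delta^{-7},\qquad\mu_i\ge-C\delta^{7n},\qquad\max\mu_i\ge\delta^2/2 . \]
Since $n\ge2$, for small $\delta$ we get
\[ \iiint k_1(u,v)k_1(v,v_0)k_1(v_0,u)\,du\,dv\,dv_0=\sum\mu_i^3\ge\frac{\delta^6}{8}-C\delta^{7(n-1)}\ge\frac{\delta^6}{16}. \]
Call $u,v$ \emph{linked} if $|k_1(u,v)|\ge\delta^{21}$. Triples with an unlinked pair contribute $O(\delta^7)$ to the integral. So the pairwise linked triples have measure at least $\delta^{28}$.

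The triples for which the lines through $M(u'-v_0')$ and $M(v'-v_0')$ make an angle less than $\ep$ have measure $O(\ep)$. Hence we can fix $v_0$ such that the set
\[ \Omega=\{(u,v):u,v,v_0\text{ are pairwise linked and this angle is at least }\ep\} \]
has measure at least $\delta^{29}$.

\subsection{Agreement on intersections}
If $u,v$ are linked, then $\Sigma_u\cap\Sigma_v$ meets a bounded region, and $k(u,v)$ is an oscillatory integral in $\zeta\in\R^{n-1}$ with phase $(\phi_u-\phi_v)\circ\pi_{u,v}$. Its amplitude has bounded support and $C^1$ norm $O(\ep^{-C})$. Lemma \ref{vdc}(3) with $r=\ep^{-3}$ yields
\begin{equation}\label{agree0}
\osc_{|\zeta|\le\ep^{-3}}(\phi_u-\phi_v)(\pi_{u,v}(\zeta))\le\delta^{-C}.
\end{equation}

Adding a constant to $\phi_u$ changes neither $|k|$ nor $d_j$. For each $u$ linked to $v_0$, we choose this constant so that $\phi_u=\phi_{v_0}$ at $\pi_{u,v_0}(0)$. If $(u,v)\in\Omega$, the angle condition shows that $\Sigma_u$, $\Sigma_v$ and $\Sigma_{v_0}$ have a common point with $|y'|\le C/\ep$. There $\phi_u$ and $\phi_v$ are both within $\delta^{-C}$ of $\phi_{v_0}$, by \eqref{agree0}. Using \eqref{agree0} once more, we obtain agreement of values:
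\begin{equation}\label{agree}
|(\phi_u-\phi_v)(\pi_{u,v}(\zeta))|\le\delta^{-C}\qquad\text{for }(u,v)\in\Omega,\ |\zeta|\le1 .
\end{equation}

By H\"older's inequality, the tuples $(u,v_1,\dots,v_{D+1},v)$ with all $(u,v_i)\in\Omega$ and $(u,v)\in\Omega$ have measure at least $\delta^{30(D+2)}$. Let $\theta_i$ be the unit vector along $M(u'-v_i')$. The tuples for which two of the lines $\R\theta_i$ make an angle less than $\ep$ have measure $O(\ep)$. So we can fix $b\in\R^n$ and $v_1,\dots,v_{D+1}$ such that, with $u_h=(b,h)$, these angles are all at least $\ep$ and the set
\[ W=\{(h,v):\ (u_h,v)\in\Omega\text{ and }(u_h,v_i)\in\Omega\text{ for all }i\} \]
has measure at least $\ep$. The surfaces $\Sigma_{u_h}$ form a foliation, and we will define $\Phi$ leaf by leaf.

\subsection{Interpolation}
Let $\Pi$ be Lagrange interpolation onto polynomials of degree at most $D$ in $\zeta$, at fixed nodes in the unit ball of $\R^{n-1}$. Fix isometries $O_i$ onto $\theta_i^\perp$. For complex $|h|\le\ep^{-3}$ define a linear map on $\mathscr P$ by
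\[ \Rcal(h)p=\big(\Pi(p[u_h]\circ\pi_{u_h,v_i})\big)_{i=1}^{D+1}. \]
By \eqref{flat} and \eqref{nearpoly}, $\Rcal(h)=\Rcal_0(h)+O(\rho\ep^{-C})$, where
\[ \Rcal_0(h)p=\big(p(O_i\zeta+s_i(h)\theta_i-b)\big)_i \]
and the $s_i$ are affine functions of size $O(\ep^{-4})$.

A nonzero element of $\mathscr P$ cannot vanish on $D+1$ distinct hyperplanes. So $p\mapsto(p\circ O_i)_i$ is injective, and it preserves degrees of homogeneity. Let $L$ be its Moore--Penrose left inverse, taken degree by degree. The \L ojasiewicz inequality, on the compact semialgebraic set of frames $(O_i)$, gives $\|L\|\le\ep^{-C}$.

Now $L\Rcal_0(h)-I$ lowers degrees, so it is nilpotent. Thus $L\Rcal_0(h)$ is invertible for \emph{every} complex $|h|\le\ep^{-3}$, with inverse of norm at most $\ep^{-C}$. The exponents so far in this subsection depend only on $n$ and $D$. So for large $A_1$ the same is true of $L\Rcal(h)$. Define
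\[ p^*_h=(L\Rcal(h))^{-1}L\,\big(\Pi(\phi_{v_i}\circ\pi_{u_h,v_i})\big)_{i=1}^{D+1}\in\mathscr P , \]
which is holomorphic in $h$.

For complex $|y|<\Gamma\ep^{-2}$, let $h(y)$ be the solution of $\sigma(u_h,y')=y_{n+1}$ with $|h|<\ep^{-3}$. It exists and is unique by \eqref{flat}. Put
\[ \Phi(y)=p^*_{h(y)}[u_{h(y)}](y') . \]
This function is holomorphic, and real for real $y$.

We define $\Hcal$ to be the family of all the functions
\[ y\mapsto\Phi(y'/\ep,\ y_{n+1}/\ep^2),\qquad|y|<\Gamma, \]
produced by this recipe. The parameters are $z$, $\rho$, $\ep$, $b$, $v_i$, $O_i$ and $p_{v_i}$. They are subject only to $\ep$ being small, $\rho\le\ep^{A_1}$, $b$ and $v_i$ being bounded, $|b-v_i'|\ge\ep$, and the angle conditions on the $\theta_i$. This family is tame. Since $\Theta_{z,\rho/\ep}(y)=\Theta_{z,\rho}(y'/\ep,y_{n+1}/\ep^2)$, our $\Phi$ is a frequency with domain $B(z,\rho/\ep)$.

\subsection{Conclusion}
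Let $(h,v)\in W$. By \eqref{agree} for the pairs $(u_h,v_i)$, the vector $\Rcal(h)p_{u_h}$ is within $\delta^{-C}$ of the data used to define $p_h^*$. Hence $\|p_{u_h}-p^*_h\|\le\delta^{-C}$. So $\Phi$ is within $\delta^{-C}$ of $\phi_{u_h}$ on bounded parts of the leaf $\Sigma_{u_h}$. By \eqref{agree} for the pair $(u_h,v)$,
\begin{equation}\label{onslices}
|\phi_v(y')-\Phi(y',\sigma(v,y'))|\le\delta^{-C}\qquad\text{for }y'=\pi_{u_h,v}(\zeta),\ |\zeta|\le1 .
\end{equation}

There is a set of $v\in E$, of measure at least $c\ep$, for which $W_v=\{h:(h,v)\in W\}$ has measure at least $c\ep$. Fix such a $v$. The map $(\zeta,h)\mapsto\pi_{u_h,v}(\zeta)$ is injective, since distinct leaves are disjoint. Its Jacobian is comparable to $|M(b-v')|^{-1}$, hence bounded below. Its values for $|\zeta|\le1$ and $h\in W_v$ are bounded, because $u_h$ and $v$ are linked. So \eqref{onslices} holds on a bounded set of $y'$ of measure at least $c\ep$.

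The functions $y'\mapsto\phi_v(y')-\Phi(y',\sigma(v,y'))$ form a tame family. By Lemma \ref{vdc}(2), the bound \eqref{onslices} extends, with a larger $C$, to a fixed ball containing all the $y'$ that correspond to $|t|\le2^{-j}$. Thus $d_j(v,\Phi)\le\delta^{-C}$ on a subset of $E$ of measure at least $c\ep$ in the chart. Theorem \ref{inverse} follows for large $C_*$. \qed

\section{Proofs of Corollary \ref{global} and Proposition \ref{smooth}}\label{s:final}

For the family in Corollary \ref{global} we have $\nabla_{y'}\sigma(x,y')=B_1x'+B_2(y'-x')$. So $M_0=B_1-B_2$, and \eqref{rot} holds. The dilations $(x',x_{n+1},t)\mapsto(\lambda x',\lambda^2x_{n+1},\lambda t)$ preserve $\gamma$, the space $\Acal$ and the conditions \eqref{CZ}. Theorem \ref{main} therefore gives a uniform bound on arbitrarily large regions, with arbitrarily large truncation parameters. The corollary follows by monotone convergence.

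For Proposition \ref{smooth} we use a construction of the kind familiar from Hilbert transforms along flat curves \cite{NW}. Let $K(t)=c\,t_1/|t|^{n+1}$. Choose smooth cutoffs $\beta_k$ with disjoint supports in annuli shrinking to the origin, such that $\beta_k=1$ on $\{a_k<|t|<b_k\}$ and $b_k/a_k\to\infty$. Put
\[ g(t)=\sum_k\lambda_k^{-1}\beta_k(t)\,t_1/|t| , \]
with $\lambda_k$ increasing so fast that $g$ is smooth and flat at $0$. Then \eqref{rot} holds, as it does for the paraboloid.

Let $f_k(x)=e^{i\lambda_kx_{n+1}}$ on a fixed large ball and $f_k=0$ elsewhere, and take $\phi=-\lambda_k|t|^2$. For $x\in U$ and large $k$,
\[ \Ccal f_k(x)\ge\Big|\int_{a_k<|t|<b_k}\sin(t_1/|t|)\,K(t)\,dt\Big|\ge c\log(b_k/a_k). \]
The right side tends to infinity, while $\|f_k\|_p$ stays bounded. \qed

\end{document}
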